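**THE GROTHENDIECK–TEICHMÜLLER GROUP AND FORMALITY IN A FIXED DIMENSION**

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

In this paper we show that the Grothendieck–Teichmüller group acts faithfully on the formality morphisms of $\mathbf R^d$ for no value of $d$, and we estimate how much of it does act.

Kontsevich constructed an $L_\infty$-quasi-isomorphism $\mathcal U:T_{poly}(\mathbf R^d)\to D_{poly}(\mathbf R^d)$, and observed that it can be changed by exotic automorphisms of $T_{poly}$ ([Ko1], 4.6.3). For *universal* formulas, written for all $d$ at once, this ambiguity is understood. By theorems of Willwacher and Dolgushev, their homotopy classes form a torsor over the group $GRT_1$. Its graded Lie algebra $\mathfrak{grt}=\bigoplus\mathfrak{grt}_n$ is freely generated by elements $\sigma_3,\sigma_5,\dots$, so that
$$\dim\mathfrak{grt}_n\sim\lambda^n/n,\qquad \lambda^3=\lambda+1,\quad\lambda=1.3247\dots$$

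A given manifold, however, has a given dimension. Denote by $\mathfrak k(d)\subset\mathfrak{grt}$ the ideal of elements which act on $T_{poly}(\mathbf R^d)$ trivially up to homotopy (see 1.3).

**Theorem.**

*1) For every $d$ there is a constant $C_d$ such that*
$$\dim\,\mathfrak{grt}_n/\mathfrak k(d)_n\le\exp\bigl(C_d\,n^{d/(d+1)}\bigr).$$
*In particular, $\dim\mathfrak k(d)_n/\dim\mathfrak{grt}_n\to1$.*

*2) For $d\le2$ one has $\mathfrak k(d)=\mathfrak{grt}$.*

*3) For $d\ge4$ one has $\mathfrak k(d)\subset[\mathfrak{grt},\mathfrak{grt}]$. Thus all generators $\sigma_k$ act non-trivially already on $\mathbf R^4$.*

*4) For $d\ge8$ none of the elements*
$$[\sigma_{k_1},[\sigma_{k_2},\dots[\sigma_{k_r},[\sigma_k,\sigma_l]]\dots]],\qquad r\ge0,\ \ k\ne l,$$
*belongs to $\mathfrak k(d)$.*

So for $d\ge8$ the Lie algebra which really acts is a non-nilpotent quotient of $\mathfrak{grt}$ of subexponential growth.

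### 0.1. Content of the paper

Section 1: cochains, graphs, and the results which we quote.

Section 2: a count of operators, which gives part 1). It also gives non-homotopic universal formulas which coincide identically in all dimensions up to $d$.

Section 3: the Taylor expansion of a graph cocycle at a linear bi-vector field.

Section 4: parts 3) and 4), by means of two solvable Lie algebras.

Section 5: the case of the plane.

### 0.2. Earlier work

The action of graphs on $T_{poly}$ comes from [Ko2]. The limit $d\to\infty$ is treated in [W1], [W2] and [Do]. In [DRW] the element $\sigma_k$ is detected on algebraic varieties through the $k$-th component of the Chern character. That method needs dimension at least $k$. The triviality of the tetrahedral flow on bi-vector fields in the plane, which is a part of 2) for $\sigma_3$, was known (see [Bo]).

The lemma in 3.2 is essentially the calculation with wheels from [Ko1], 8.3.3.1. Its relation with $GRT_1$ was pointed out in [Ko3]. Producing identities by comparing two rates of growth is a standard device for algebras with polynomial identities (see [Re]). The polynomials $(s+t)^k-s^k-t^k$ of 4.2 are familiar from the Galois action on metabelian fundamental groups (see [Ih]).

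### 0.3. What is not proved

The theorem is much narrower in scope than the formality theorem itself, and it does not describe $\mathfrak k(d)$ exactly for $d\ge3$. For $d=3$ we prove only part 1). We do not know whether the growth of $\mathfrak{grt}/\mathfrak k(d)$ is polynomial.

## 1. Cochains and graphs

### 1.1. The deformation complex

The ground field is $\mathbf R$. We write elements of $T=T_{poly}(\mathbf R^d)$ as functions of even variables $x^1,\dots,x^d$ and odd variables $\theta_1,\dots,\theta_d$. A $p$-vector field is given degree $p-2$. On $T^{\otimes N}$ there are odd operators
$$\tau_{ab}=\sum_{i=1}^d\Bigl(\partial^{(a)}_{\theta_i}\partial^{(b)}_{x^i}+\partial^{(b)}_{\theta_i}\partial^{(a)}_{x^i}\Bigr),\qquad 1\le a\ne b\le N,$$
where the superscript indicates the factor. Let $m:T^{\otimes N}\to T$ be the product. Up to a sign, the Schouten bracket is $\{\gamma,\gamma'\}=m\,\tau_{12}(\gamma\otimes\gamma')$.

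A *cochain* of arity $N$ is a graded symmetric polydifferential operator $c:T^{\otimes N}\to T$. It is the same thing as a homogeneous vector field $\gamma\mapsto c(\gamma,\dots,\gamma)/N!$ on the graded space $T$. Hence cochains form a graded Lie algebra $C^\bullet(d)$. The commutator with the Schouten bracket is a differential of degree $1$:
$$(\delta h)(\gamma_1,\dots,\gamma_N)=\sum_i\pm\{\gamma_i,h(\dots\widehat{\gamma_i}\dots)\}+\sum_{i<j}\pm h(\{\gamma_i,\gamma_j\},\dots\widehat{\gamma_i}\dots\widehat{\gamma_j}\dots).\tag{1}$$

The exponential of a cocycle of degree $0$ and arity at least $2$ is an $L_\infty$-automorphism of $T$. The exponential of a coboundary is homotopic to the identity.

### 1.2. The graph complex

The complex $GC$ is spanned by connected graphs without loops and multiple edges, all of whose vertices have valence at least $3$. The edges are ordered, and an odd permutation of edges changes the sign. A graph with $N$ vertices and $E$ edges has degree $2N-2-E$. A graph of degree $0$ has $n+1$ vertices and $2n$ edges for some $n$, called its *weight*.

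With a graph $\Gamma$ one associates the cochain $\rho_d(\Gamma)$, the symmetrization of
$$m\circ\prod_{\{a,b\}\in E_\Gamma}\tau_{ab}.$$
The map $\rho_d:GC\to C^\bullet(d)$ is a homomorphism of differential graded Lie algebras ([Ko2], [W1]).

If we expand all $\tau_{ab}$, every edge acquires a direction and an index $i$. It applies $\partial_{\theta_i}$ to its source and $\partial_{x^i}$ to its target.

The *wheel* $W_n$ consists of a cycle of length $n$ and one more vertex, the hub, joined to all the others.

We use the following known results.

a) $H^0(GC)$ is isomorphic to $\mathfrak{grt}$ as a Lie algebra graded by weight. A cocycle representing $\sigma_k$ contains $W_k$ with a non-zero coefficient [W1].

b) Every class in $H^\bullet(GC)$ has a representative consisting of graphs without cut vertices, i.e. graphs which stay connected after the removal of any one vertex ([CGV], see also [W1]).

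c) The elements $\sigma_3,\sigma_5,\dots$ generate a free Lie algebra [Br], and this Lie algebra is the whole of $\mathfrak{grt}$ ([O], see also [W3]).

d) The group $GRT_1$ acts simply transitively on homotopy classes of universal (stable) formality morphisms, by composition with exponentials of graph cocycles [Do]. Here homotopies are also required to be universal.

The second half of c) serves only to state the results briefly. Non-faithfulness needs only the first half.

### 1.3. The kernels

**Definition.** *The ideal $\mathfrak k(d)$ is the kernel of the homomorphism $\mathfrak{grt}=H^0(GC)\to H^0(C^\bullet(d))$ induced by $\rho_d$.*

The differential raises arity by one, so this ideal is graded by weight.

**Lemma.** $\mathfrak k(d+1)\subset\mathfrak k(d)$.

**Proof:** let $\rho_{d+1}(\Gamma)=\delta h$. Apply $h$ to arguments which do not depend on $x^{d+1},\theta_{d+1}$, and put $x^{d+1}=\theta_{d+1}=0$ in the result. By (1), the cochain $h'$ so obtained satisfies $\delta h'=\rho_d(\Gamma)$. *Q.E.D.*

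Thus it suffices to prove parts 2), 3), 4) for $d=2,4,8$ respectively.

## 2. The action is not faithful

### 2.1. Counting operators

**Lemma.** *The operators $\rho_d(\Gamma)$, where $\Gamma$ runs over graphs of degree $0$ and weight $n$, span a space of dimension at most $\exp(C_d\,n^{d/(d+1)})$.*

**Proof:** let $P=\mathbf R[\partial_x]\otimes\Lambda[\partial_\theta]$. Each of our operators has the form $m\circ D$, where $D\in P^{\otimes(n+1)}$ is graded symmetric. It has total degree $4n$ and positive degree in every factor.

Such tensors are spanned by symmetrized products of monomials. Hence the dimension is at most the number $a_{4n}$ of multisets of non-constant monomials in $P$ of total degree $4n$.

The generating function of the non-constant monomials is
$$A(q)=\Bigl(\frac{1+q}{1-q}\Bigr)^d-1,$$
and therefore
$$\sum_j a_jq^j=\exp\sum_{r\ge1}\frac{A(q^r)}r.$$
The function $t^dA(e^{-t})$ is bounded for $t>0$, say by $B$. So for every $t>0$
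$$\log a_{4n}\le 4nt+B\,t^{-d}\sum_{r\ge1}r^{-d-1}.$$
It remains to take $t=n^{-1/(d+1)}$. *Q.E.D.*

### 2.2. Proof of part 1)

We prove a little more. Let $Z\subset GC$ be the Lie algebra of cocycles of degree $0$. Let $\mathfrak s(d)\subset\mathfrak k(d)$ be the ideal of classes which have a representative $\Gamma$ with $\rho_d(\Gamma)=0$.

The Lie algebra $\mathfrak{grt}/\mathfrak s(d)$ is a quotient of $\rho_d(Z)$. By 2.1, the codimension of $\mathfrak s(d)_n$ in $\mathfrak{grt}_n$ is at most $\exp(C_d\,n^{d/(d+1)})$. The same bound then holds for $\mathfrak k(d)_n$. *Q.E.D.*

**Corollary.** *For every $d$ there is an infinite-dimensional family of pairwise non-homotopic universal formality morphisms which are all equal to $\mathcal U$ on $\mathbf R^e$ for every $e\le d$.*

**Proof:** by c) the ideal $\mathfrak s(d)$ is infinite-dimensional. For each of its elements choose a representative $\Gamma$ with $\rho_d(\Gamma)=0$. Then $\rho_e(\Gamma)=0$ for all $e\le d$. Take the morphisms $\mathcal U\circ\exp\Gamma$ and apply d). *Q.E.D.*

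## 3. Expansion at a linear bi-vector field

### 3.1. Taylor coefficients

Let $\pi$ be a bi-vector field. For a cochain $c$ of arity $N$ put
$$c_r(\gamma_1,\dots,\gamma_r)=c^\pi_r(\gamma_1,\dots,\gamma_r):=\frac{1}{(N-r)!}\,c(\pi,\dots,\pi,\gamma_1,\dots,\gamma_r).$$
These are the Taylor coefficients at $\pi$ of the corresponding vector field.

Let $c,c'$ have degree $0$, and let $c_0=c'_0=0$. The usual formula for the commutator of vector fields gives $[c,c']_0=0$ and
$$[c,c']_1=c_1c'_1-c'_1c_1,$$
$$[c,c']_2(\gamma,\gamma')=c_1c'_2(\gamma,\gamma')+c_2(c'_1\gamma,\gamma')+c_2(\gamma,c'_1\gamma')-(c\leftrightarrow c').\tag{2}$$

Now suppose that $c=\delta h$ and $\{\pi,\pi\}=0$. If $\{\pi,\gamma\}=0$, then (1) gives
$$c_1(\gamma)=\pm\{\pi,h_1\gamma\}\pm\{\gamma,h_0\}.\tag{3}$$
If also $\{\pi,\gamma'\}=\{\gamma,\gamma'\}=0$, then
$$c_2(\gamma,\gamma')=\pm\{\pi,h_2(\gamma,\gamma')\}\pm\{\gamma,h_1\gamma'\}\pm\{\gamma',h_1\gamma\}.\tag{4}$$

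### 3.2. Wheels

Let $\pi=\frac12\sum\pi^{ij}_l\,\theta_i\theta_j\,x^l$ be a linear bi-vector field, not necessarily a Poisson one. Define a matrix $A_\pi$ of commuting differential operators by
$$(A_\pi)^j_l=\sum_i\pi^{ij}_l\,\partial_{x^i}.$$
This is the matrix of $ad\bigl(\sum_i\partial_{x^i}\otimes x^i\bigr)$ for the bracket $[x^i,x^j]=\sum_l\pi^{ij}_lx^l$.

**Lemma.** *Let $\Gamma\in GC$ be a combination of graphs of degree $0$ and weight $n$ without cut vertices, and let $c=\rho_d(\Gamma)$. Then*
$$c_0=0,\qquad c_1=\kappa(\Gamma)\,Trace\,(A_\pi^n).$$
*The number $\kappa(\Gamma)$ does not depend on $d$ and $\pi$. It is non-zero iff $\Gamma$ contains $W_n$.*

**Proof:** consider a non-zero term in the expansion of a graph. At a vertex carrying $\pi$ at most two edges start and at most one edge ends. The valence is at least $3$, so both bounds are attained. If all $n+1$ vertices carried $\pi$, there would be $2n+2$ edges. Hence $c_0=0$.

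Now let one vertex $v$ carry $\gamma$. All $2n$ edges start at the other $n$ vertices. Remove $v$. In the remaining graph exactly one edge ends at each vertex. At least one edge starts at each vertex, because there are no double edges to $v$. So exactly one starts, and the remaining graph is a disjoint union of oriented cycles. Since $v$ is not a cut vertex, there is only one cycle. Our graph is therefore $W_n$, with hub $v$.

Order the edges so that at each vertex of the cycle the spoke is followed by the outgoing edge of the cycle. These pairs are even operators. After summation over indices the term equals $\pm Trace(A_\pi^n)\gamma$, with a sign depending only on $n$.

The choices of the hub and of the orientation of the cycle are permuted transitively by automorphisms of $W_n$. If $W_n\ne0$ in $GC$, all these automorphisms are even on edges. So the corresponding terms are equal and do not cancel. *Q.E.D.*

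## 4. Two solvable Lie algebras

### 4.1. Dimension four: proof of part 3)

Take even coordinates $u,y_1,y_2,y_3$, with odd partners $\alpha,\eta_1,\eta_2,\eta_3$. Consider the Poisson structure
$$\pi=\sum_{i=1}^3\lambda_i\,\alpha\,\eta_i\,y_i,\qquad(\lambda_1,\lambda_2,\lambda_3)=(1,1,-2).$$
We have
$$\{\pi,\cdot\}=\sum_i\lambda_i\bigl(\eta_iy_i\,\partial_u+\alpha(\eta_i\partial_{\eta_i}-y_i\partial_{y_i})\bigr),$$
$$Trace(A_\pi^n)=\bigl(2+(-2)^n\bigr)\partial_u^n.$$
Since $\sum\lambda_i=0$, the element $\gamma=p(u)\,\eta_1\eta_2\eta_3$ satisfies $\{\pi,\gamma\}=0$ for every polynomial $p$.

For $X\in T$ let $\epsilon(X)$ be the coefficient of $\eta_1\eta_2\eta_3$ in $X|_{y=\alpha=0}$. It is a function of $u$. The formula for $\{\pi,\cdot\}$ shows that $\epsilon\{\pi,X\}=0$ for all $X$.

Take an element of $\mathfrak k(4)_n$, where $n\ge3$. Represent it by $\Gamma$ as in b), and write $\rho_4(\Gamma)=\delta h$. Applying $\epsilon$ to (3) and using 3.2, we get
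$$\kappa(\Gamma)\bigl(2+(-2)^n\bigr)\,p^{(n)}(u)=\pm\epsilon\{\gamma,h_0\}.$$
The right side is a differential operator of order at most one in $p$. Hence $\kappa(\Gamma)=0$.

By c), a homogeneous element outside $[\mathfrak{grt},\mathfrak{grt}]$ is a non-zero multiple of some $\sigma_k$ plus a sum of commutators. Represent the generators as in b), and the commutators by commutators of these representatives. By 3.1 and 3.2 the commutators have $c_1=0$, because operators with constant coefficients commute. By a) the representative of $\sigma_k$ has $\kappa\ne0$. So the same equation shows that such an element does not lie in $\mathfrak k(4)$. *Q.E.D.*

### 4.2. Dimension eight: proof of part 4)

The first Taylor coefficient does not see commutators. We now use the second one.

#### 4.2.1. Two commuting polyvector fields

Take even coordinates $u,v,y_1,\dots,y_5,z$, with odd partners $\alpha,\beta,\eta_1,\dots,\eta_5,\zeta$. Put
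$$\pi=\sum_{i=1}^5\lambda_i\,\eta_i\,y_i+\eta_1\eta_2\,y_3,\qquad(\lambda_1,\dots,\lambda_5)=(\alpha,\ \beta,\ \alpha+\beta,\ -2\alpha,\ -2\beta).$$
This is a Poisson structure. Indeed, the $y_i$ span a nilpotent Lie algebra with the single bracket $[y_1,y_2]=y_3$. The elements $u,v$ act on it by commuting diagonal derivations, and $z$ is central. We have
$$\begin{aligned}\{\pi,\cdot\}={}&(\eta_1y_1+\eta_3y_3-2\eta_4y_4)\,\partial_u+(\eta_2y_2+\eta_3y_3-2\eta_5y_5)\,\partial_v\\&+\sum_i\lambda_i(\eta_i\partial_{\eta_i}-y_i\partial_{y_i})+y_3(\eta_2\partial_{y_1}-\eta_1\partial_{y_2})+\eta_1\eta_2\,\partial_{\eta_3}.\end{aligned}\tag{5}$$

For polynomials $p,q$ put
$$F_p=p(u)\,y_2\,\eta_3\,\zeta\,\eta_1\eta_4,\qquad G_q=q(v)\,y_1\,z\,\eta_2\eta_3\eta_5.$$
Let $\epsilon(X)$ now be the coefficient of $\eta_1\cdots\eta_5$ in $X|_{y=z=\alpha=\beta=\zeta=0}$. It is a function of $u$ and $v$.

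**Lemma.** *One has $\{\pi,F_p\}=\{\pi,G_q\}=\{F_p,G_q\}=0$. Moreover, for every $X\in T$,*
$$\epsilon\{\pi,X\}=\epsilon\{F_p,X\}=\epsilon\{G_q,X\}=0.$$

**Proof:** the third term of (5) multiplies $F_p$ by $\lambda_1+\lambda_3+\lambda_4-\lambda_2=0$. It multiplies $G_q$ by $\lambda_2+\lambda_3+\lambda_5-\lambda_1=0$. Every other term either differentiates in an absent variable, or produces the square of an odd variable.

Both $F_p$ and $G_q$ are divisible by $\eta_3$, and neither depends on $y_3$. So every term of their bracket contains $\eta_3^2$.

All terms of (5) except the last one have a coefficient divisible by some $y_i$, by $\alpha$ or by $\beta$. The image of the last term does not contain $\eta_3$. Thus $\epsilon\{\pi,X\}=0$.

Finally, $F_p$ is divisible by $y_2\zeta$, and $G_q$ is divisible by $y_1z$. One differentiation cannot remove both factors. *Q.E.D.*

#### 4.2.2. A metabelian representation

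Choose cocycles $\Gamma_k$ representing $\sigma_k$ as in b), and put $\kappa_k=\kappa(\Gamma_k)\ne0$. Let $L\subset Z$ be the Lie algebra which they generate.

Let $\Gamma\in L$ and $c=\rho_8(\Gamma)$. We claim that
$$c_0=0,\qquad c_1=P_\Gamma(\partial_u,\partial_v)$$
for some polynomial $P_\Gamma(s,t)$. Indeed, $A_\pi$ is triangular, so by 3.2
$$P_{\Gamma_k}=\kappa_k\bigl((s+t)^k+(1-2^k)(s^k+t^k)\bigr).$$
For commutators we have $P_\Gamma=0$ by 3.1. Put
$$M_\Gamma(s,t)=P_\Gamma(s,t)-P_\Gamma(s,0)-P_\Gamma(0,t).$$
Then
$$M_{\Gamma_k}=\kappa_k\bigl((s+t)^k-s^k-t^k\bigr).\tag{6}$$

The coefficients of $\pi$ do not depend on $u$ and $v$. Hence there is a polynomial $S_\Gamma(s,t)$ such that
$$\epsilon\,c_2(F_p,G_q)=S_\Gamma(\partial_u,\partial_v)\,\bigl(p(u)q(v)\bigr).$$

**Lemma.** *If the class of $\Gamma\in L$ lies in $\mathfrak k(8)$, then $S_\Gamma=0$. For all $\Gamma,\Gamma'\in L$,*
$$S_{[\Gamma,\Gamma']}=M_\Gamma S_{\Gamma'}-M_{\Gamma'}S_\Gamma,\qquad M_{[\Gamma,\Gamma']}=0.$$

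**Proof:** the first statement follows from (4) and 4.2.1.

For the second, note that $\epsilon$ commutes with $\partial_u$ and $\partial_v$. Also, $c_1$ replaces $p$ in $F_p$ by $P_\Gamma(\partial_u,0)p$, and $q$ in $G_q$ by $P_\Gamma(0,\partial_v)q$. Now apply $\epsilon$ to (2). *Q.E.D.*

#### 4.2.3. One value of the polynomial $S$

**Lemma.** $S_{\Gamma_k}(0,t)=\pm\kappa_k\,k(k-1)\,t^{k-2}$, *with a sign independent of $k$.*

**Proof:** let $c=\rho_8(\Gamma_k)$ and $p=1$. In any non-zero term of $c_2(F_1,G_q)$, the $k-1$ vertices carrying $\pi$ are the sources of $2k-2$ edges. So exactly two edges start at the two other vertices.

For the term to survive under $\epsilon$, these two edges must remove $\zeta$ and one of the two copies of $\eta_3$. Thus the even factor $\eta_1\eta_4$ of $F_1$ is not differentiated, and
$$\epsilon\,c_2(F_1,G_q)=\epsilon\bigl(\eta_1\eta_4\cdot c_2(\phi,G_q)\bigr),\qquad\phi:=y_2\,\eta_3\,\zeta.$$

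Now $\phi$ is itself a linear bi-vector field. Applying 3.2 to $\pi+a\phi$, we get
$$c^\pi_2(\phi,G_q)=\frac{d}{da}\Big|_{a=0}c_1^{\pi+a\phi}(G_q)=k\,\kappa_k\,Trace\,(A_\pi^{k-1}A_\phi)\,G_q.$$

The only non-zero entries of $A_\phi$ are
$$(A_\phi)^{z}_{y_2}=\partial_{y_3},\qquad (A_\phi)^{y_3}_{y_2}=-\partial_z.$$
The matrix $A_\pi$ preserves the span of the basis vectors $y_2,y_3$:
$$y_2\mapsto\partial_v\otimes y_2+\partial_{y_1}\otimes y_3,\qquad y_3\mapsto(\partial_u+\partial_v)\otimes y_3.$$
Therefore
$$Trace\,(A_\pi^{k-1}A_\phi)=-\partial_z\,\partial_{y_1}\sum_{i+j=k-2}\partial_v^{\,i}(\partial_u+\partial_v)^j.$$
Since $G_q$ does not depend on $u$, this operator sends it to $-(k-1)\,q^{(k-2)}\,\eta_2\eta_3\eta_5$. *Q.E.D.*

#### 4.2.4. End of the proof

By (6), we have $M_{\Gamma_k}\equiv\kappa_k\,k\,s\,t^{k-1}$ modulo $s^2$. So 4.2.2 and 4.2.3 give
$$S_{[\Gamma_k,\Gamma_l]}\equiv\pm\kappa_k\kappa_l\,kl\,(l-k)\,s\,t^{k+l-3}\pmod{s^2}.$$
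This is not zero for $k\ne l$.

For $\Gamma=[\Gamma_{k_1},\dots[\Gamma_{k_r},[\Gamma_k,\Gamma_l]]\dots]$ we obtain
$$S_\Gamma=M_{\Gamma_{k_1}}\cdots M_{\Gamma_{k_r}}\,S_{[\Gamma_k,\Gamma_l]}\ne0.$$
By 4.2.2, the class of $\Gamma$ does not lie in $\mathfrak k(8)$. *Q.E.D.*

### 4.3. Remark

A commutator of $r$ elements of $\mathfrak{grt}$ has depth at least $r$. Thus for $d\ge8$ the ideal $\mathfrak k(d)$, large as it is, contains no term of the depth filtration.

## 5. The plane

### 5.1. Passing to trivial coefficients

This reduction is standard in Gelfand–Fuks theory (see [Fu], [W2]).

Let $\mathbf g$ be the space of formal power series in $x,\theta$ of total order at least $2$. It is closed under the Schouten bracket. Let $(K,\partial)$ be its continuous cochain complex with trivial coefficients. Thus $K$ is the free graded commutative algebra generated by the Taylor coefficients of elements of $\mathbf g$. A coefficient of a $p$-vector field has degree $2-p$.

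An element $a\in K$ of positive arity defines a unique cochain $\hat a\in C^{\deg a-2}(d)$ with the following properties:

- it commutes with translations in $x$ and $\theta$;
- it vanishes if one of its arguments is an affine function of $x,\theta$;
- on arguments from $\mathbf g$, its value at $x=\theta=0$ is $a$.

The cochain $\delta\hat a$ again has the first two properties. Indeed, if one argument is an affine function $\ell$, the remaining terms of (1) express the invariance of $\hat a$ under the translation $\{\ell,\cdot\}$. On arguments from $\mathbf g$ the first sum in (1) vanishes at the origin. Hence $\delta\hat a=\pm\widehat{\partial a}$.

All vertices of our graphs have valence at least $3$, so every $\rho_d(\Gamma)$ has the form $\hat a$. Part 2) is therefore a consequence of the following statement.

**Theorem.** *For $d=2$ one has $H^2(K)=0$.*

We prove it in 5.3 and 5.4.

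### 5.2. The complex in low degrees

Let $\mathbf m\subset\mathbf R[[x^1,x^2]]$ be the maximal ideal. The space $\mathbf g$ consists of three parts:

- functions $f\in\mathbf m^2$;
- the Lie algebra $\mathbf v$ of vector fields vanishing at $0$;
- all bi-vector fields $\pi=g\,\partial_1\wedge\partial_2$.

Put
$$g_0=g(0),\qquad g_i=\partial_ig(0),\qquad tr\,Y=(div\,Y)(0),$$
$$H_f=g\cdot(\partial_1f\,\partial_2-\partial_2f\,\partial_1).$$

The ring $K^0$ consists of polynomials $a(\pi)$ in the Taylor coefficients of $g$. The Lie algebra $\mathbf v$ acts on it by
$$(Y\cdot a)(\pi)=-\tfrac d{d\varepsilon}\big|_{\varepsilon=0}\,a(\pi+\varepsilon L_Y\pi).$$
In particular, $Y\cdot g_0=tr\,Y\cdot g_0$.

An element of $K^1$ is a polynomial $b(\pi;Y)$, linear in $Y\in\mathbf v$. Up to overall signs, $(\partial a)(Y)=Y\cdot a$, and $\partial b$ has two components:
$$Y\cdot b(Z)-Z\cdot b(Y)-b([Y,Z])\quad(Y,Z\in\mathbf v),\qquad b(\pi;H_f)\quad(f\in\mathbf m^2).\tag{7}$$

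### 5.3. Symplectic germs

**Lemma.** $H^2(K[g_0^{-1}])=0$.

**Proof:** give the coefficient of a monomial of order $j$ in $x,\theta$ the auxiliary weight $j-2$. The differential preserves this weight.

Filter $K[g_0^{-1}]$ by the number of generators other than $g_0^{\pm1}$ in a monomial. Each such generator has positive degree or positive auxiliary weight. So the filtration is finite in any fixed degree and weight.

The associated graded complex is the symmetric algebra over $\mathbf R[g_0^{\pm1}]$ on the dual of the complex
$$\mathbf m^2\longrightarrow\mathbf v\longrightarrow\mathbf m.$$
Up to the invertible factor $\pm g_0$, its maps are
$$f\mapsto\partial_1f\,\partial_2-\partial_2f\,\partial_1,\qquad Y\mapsto div\,Y-tr\,Y.$$
By the Poincaré lemma, the cohomology of this complex is spanned by the Euler vector field.

Hence the associated graded complex has cohomology $\mathbf R[g_0^{\pm1}]\otimes\Lambda[tr]$, which vanishes in degree $2$. *Q.E.D.*

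### 5.4. Removing the pole

Let $c\in K^2$ be closed. By 5.3, we have $c=\partial b$ for some $b\in g_0^{-r}K^1$. Suppose that $r\ge1$. We show that $r$ can be lowered.

Let $B(\pi;Y)$ be the restriction of $g_0^r\,b$ to the $\mathbf v$-invariant hyperplane $\Pi=\{g_0=0\}$. Since $c$ has no pole, (7) gives two identities on $\Pi$:
$$B(\pi;H_f)=0\qquad\text{for }f\in\mathbf m^2,\tag{8}$$
$$Y\cdot B(Z)-Z\cdot B(Y)-B([Y,Z])=r\,\bigl(tr\,Y\cdot B(Z)-tr\,Z\cdot B(Y)\bigr).\tag{9}$$

For $\pi\in\Pi$ and any $f\in\mathbf m$, the field $H_f$ lies in $\mathbf v$ and preserves $\pi$. So $(H_f\cdot a)(\pi)=0$ for every $a$. We also have
$$tr\,H_{x^1}=g_2,\qquad tr\,H_{x^2}=-g_1,\qquad[H_{x^1},H_{x^2}]=H_g.$$

Put $B_i(\pi)=B(\pi;H_{x^i})$. These are polynomials on $\Pi$. By (8),
$$B(\pi;H_g)=g_1B_1+g_2B_2.$$
Evaluate (9) at $\pi$ with $Y=H_{x^1}$ and $Z=H_{x^2}$. We get
$$(r+1)(g_1B_1+g_2B_2)=0.$$
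Thus $B_1=a\,g_2$ and $B_2=-a\,g_1$ for a polynomial $a$.

Replace $b$ by $b+\frac1r\partial(a\,g_0^{-r})$. This adds $\frac1r\,Y\cdot a-tr\,Y\cdot a$ to $B(Y)$, and so makes $B_1=B_2=0$. Together with (8), we now have
$$B(\pi;H_f)=0\qquad\text{for all }\pi\in\Pi,\ f\in\mathbf m.\tag{10}$$

Fix $\pi$ and $f$, and put $Z=H_f$. Let $Y\in\mathbf v$. Under the variation of $(\pi,f)$ by $(L_Y\pi,Yf)$, the field $H_f$ varies by $[Y,Z]$. Differentiating (10), we see that $Y\cdot B(Z)-B([Y,Z])$ vanishes at $\pi$. The terms $Z\cdot B(Y)$ and $B(Z)$ vanish there too. So (9) reduces to
$$r\cdot tr\,Z\cdot B(\pi;Y)=0.$$
Taking $f=x^1$, we get $g_2B=0$, and hence $B=0$. Thus $b\in g_0^{-(r-1)}K^1$.

By induction we reach $r=0$, so $c$ is exact in $K$. This proves the theorem from 5.1, and with it part 2). *Q.E.D.*

**Corollary.** *Any two universal formality morphisms become homotopic on $\mathbf R^2$.*

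**Proof:** by d), up to homotopy they differ by the exponential of a graph cocycle. By part 2), this cocycle acts on $T_{poly}(\mathbf R^2)$ by a coboundary. *Q.E.D.*
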